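\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Zero in the spectrum and almost aspherical manifolds]
{On the zero-in-the-spectrum conjecture for almost aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $c$ and all large $n$ we construct a closed smooth manifold $M^n$ which becomes aspherical after attaching finitely many cells of dimensions between $c$ and $n-c$, and for which the Laplacian on the $L^2$ forms of the universal covering is invertible in all degrees. We also show that the Strong Novikov Conjecture, in its reduced form, fails for the fundamental group of a closed aspherical manifold.
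\end{abstract}

\maketitle

\section{\bf The Main result}

The following problem goes back to M. Gromov (cf. \cite{G1}, p. 120, and \cite{G2}, p. 238).

\subsection*{Conjecture A}{\it If $M$ is a closed aspherical manifold, then for some $p$ the Laplacian on the square integrable $p$-forms of the universal covering $\tilde M$ has zero in its spectrum.}

By the Strong Novikov Conjecture for a group $\pi$ we mean rational injectivity of the assembly map $\mu: K_\ast(B\pi)\to K_\ast(C^\ast_r(\pi))$. It implies Conjecture A, cf. \cite{L}. More generally, it puts zero in the spectrum for every closed oriented $M^n$ with fundamental group $\pi$ whose class in $H_n(B\pi;\Q)$ is nonzero.

M. Farber and S. Weinberger \cite{FW} showed that asphericity cannot be dropped, and N. Higson, J. Roe and T. Schick \cite{HRS} determined which fundamental groups occur. Their manifolds are far from aspherical, since their fundamental classes vanish in $H_n(B\pi)$.

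The recent preprint \cite{O} disproves the Strong Novikov Conjecture for a finitely generated torsion-free group. It does not provide a finite presentation of this group, let alone a finite classifying space.

A manifold is aspherical when no cells have to be attached to it in order to obtain $B\pi$. We show that Conjecture A becomes false as soon as one allows finitely many cells of large dimension and large codimension.

\begin{theorem}\label{thm1}
For any $c\ge 3$ and any sufficiently large $n$ there is a closed orientable smooth $n$-manifold $M$ such that:
\begin{enumerate}
\item[(i)] zero is not in the spectrum of the Laplacian on $L^2$-forms of any degree on $\tilde M$;
\item[(ii)] one obtains an aspherical complex by attaching to $M$ finitely many cells of dimensions between $c$ and $n-c$.
\end{enumerate}
\end{theorem}

In particular, for $\pi=\pi_1(M)$ the map $H^i(\pi;V)\to H^i(M;V)$ is an isomorphism for every $\Z[\pi]$-module $V$, both for $i\le c-2$ and for $i>n-c$. We do not settle Conjecture A itself. That would require $c>n/2$, whereas our $n$ grows exponentially with $c$. We do show that the hypothesis from which Conjecture A is usually deduced fails among aspherical manifolds.

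\begin{theorem}\label{thm2}
There is a closed aspherical smooth manifold whose fundamental group does not satisfy the Strong Novikov Conjecture.
\end{theorem}

This concerns the reduced $C^\ast$-algebra only. It says nothing about the maximal assembly map or about homotopy invariance of higher signatures.

Let $U$ be the group of real upper unitriangular $d\times d$ matrices, let $A\subset U$ be the subgroup of integer matrices, and let $N=U/A$. Both theorems rest on the following one.

\begin{theorem}\label{thm3}
For every sufficiently large $d\equiv 2\pmod 8$ one can attach finitely many $1$-cells and $2$-cells to the nilmanifold $N$ so that the resulting complex $Y$ is aspherical and the index of the Dirac operator of $N$ vanishes in $K_1(C^\ast_r(\pi_1Y))$.
\end{theorem}

The scheme by which the index is killed is that of \cite{O}. A tower of expanders is labelled by a small alphabet, in such a way that long paths are determined by their labels. A random nilpotent covering of the tower defines a small cancellation group, and an Eilenberg swindle is performed along the tower. We use no result of \cite{O}, since we need an effective construction of an aspherical complex. Our tower comes from the linear action of a thin subgroup of $SL_2(\Z)$ on the torus, and a short geometric argument transfers operator norms from the graph to the group. The complex is then made finite by a relative form of M. Sapir's aspherical Higman embedding theorem \cite{S}, which we prove in the Appendix. Theorem \ref{thm1} follows by surgery, with rational approximation of $C^\ast$-coefficients as in \cite{FW}, and by repeated use of the reflection trick of M. Davis \cite{D}.

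\section{\bf Proofs of Theorems 1, 2 and 3}

{\bf A. Small cancellation.} A {\it labelled graph} is a graph $\Theta$ immersed in a finite bouquet of circles. Let $\FF$ be the fundamental group of the bouquet. Labels of paths are words in $\FF$, read from right to left. Attaching trees to $\Theta$, we obtain a covering $X$ of the bouquet. Elements of $\C[\FF]$ act on $\ell^2(X)$, and their matrix coefficients are weighted numbers of paths. We will often use the following remark:
\begin{equation}\label{star}
\text{\it a reduced path in $X$ meets $\Theta$ in a connected set.}
\end{equation}

A {\it voltage} assigns to each edge $e:v\to v'$ of $\Theta$ an element $\omega_e\in A$. We put $\omega_e=1$ on the attached trees. A voltage determines a map $\Theta\to N$ and a covering $\tilde X=X\times A$ with edges $(v,g)\to(v',\omega_eg)$. Let $\tilde\Theta$ be the part of $\tilde X$ over $\Theta$.

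\begin{proposition}\label{sc}
Let $\Theta$ be connected and let some letter occur in it exactly once. Suppose that, whenever a subpath of a simple closed path $\gamma$ in $\tilde\Theta$ has length at least $|\gamma|/12$, its projection is the only path in $\Theta$ with its label. Let $K$ be the double mapping cylinder of the maps from $\Theta$ to the bouquet and to $N$. Then $K$ is aspherical and $A\subset\pi_1K$.

If $\tilde\Theta$ has girth at least $12r$, where $r\ge1$, then no letter is trivial in $\pi_1K$, and
\[
\|x\|_{C^\ast_r(\pi_1K)}\le 2\,\|x\|_{\ell^2(\tilde X)}
\]
for any matrix $x$ over $\C[\FF]$ supported on words of length at most $r$.
\end{proposition}

\begin{proof}
Let $\Theta'$ be a component of $\tilde\Theta$, let $A'\subset A$ be its deck group, and let $G$ be the quotient of $\FF$ by the labels of closed paths in $\Theta'$. By our assumptions $A'$ is the full group of label preserving automorphisms of $\Theta'$, and $\Theta'$ satisfies the graphical small cancellation condition $Gr'(1/12)$. We use two standard facts, cf. \cite{GS}, \S 2.

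First, $\Theta'$ embeds in the Cayley graph of $G$. We call its translates {\it sheets}; a path common to two sheets is a piece. Second, a simple geodesic bigon bounds either one face or a ladder of faces whose rungs are pieces, each face being bounded by a simple closed path in a sheet. Suppose that two geodesics from $1$ reach the same vertex, or the same midpoint of an edge, from different directions. Considering the last face, we see that they end with segments of length at least $5|\gamma|/12$ of one simple closed path $\gamma$ in a sheet.

Let $K'$ be the double mapping cylinder formed with $U/A'$ in place of $N$. Then $\pi_1K'=G\supset A'$ and $\pi_1K=G\ast_{A'}A$, and $K$ is aspherical if $K'$ is. The universal covering of $K'$ is homotopy equivalent to the Cayley graph with a cone over each sheet. Take finite connected subgraphs of finitely many sheets, and relabel each edge by its own name in the Cayley graph. Their disjoint union satisfies the graphical condition $C(6)$, so its presentation complex is aspherical (\cite{Gr}, Theorem 2.18). Up to homotopy, this complex is obtained from the corresponding finite part of the coned Cayley graph by identifying the vertices, which only adds a bouquet of circles. Hence $K'$ is aspherical.

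Let the {\it height} in the Cayley graph be the distance from $1$. We claim that {\it a cyclically reduced closed path $\sigma$, on which the height varies by at most $3r$, lies in one sheet.} Choose a geodesic from $1$ to each local minimum of the height on $\sigma$. Each local maximum is then reached by two geodesics, through the two adjacent minima. This gives a path $\gamma_i$ in a sheet, as above, and $\gamma_i$ contains the part of $\sigma$ between these minima. Consecutive paths $\gamma_i$, $\gamma_{i+1}$ share a segment below their common minimum. Its length is at least $5l/12-3r>l/12$, where $l=\min(|\gamma_i|,|\gamma_{i+1}|)$. So they lie in the same sheet, and the claim follows. In particular no letter is trivial in $G$.

Consider the subgraph spanned by the vertices with heights in $[(i-1)r,(i+2)r)$. By the claim, all cycles in one component of it lie in one sheet. Hence each component lifts to $\tilde X$. It follows that $\|x\xi\|\le\|x\|_{\ell^2(\tilde X)}\|\xi\|$ whenever $\xi$ is supported at heights in $[ir,(i+1)r)$. Each vertex belongs to at most three of these subgraphs, so the required inequality holds with the constant $\sqrt3$.
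\end{proof}

{\bf B. A thin group.} The commutator subgroup of the congruence subgroup $\Gamma(2)\subset SL_2(\Z)$ is free of infinite rank, and its nontrivial elements are hyperbolic. It has finitely generated subgroups with critical exponent arbitrarily close to $1$, cf. \cite{BK}, \S 1. Fix a finitely generated subgroup
\[
\Lambda=\Lambda_0\ast\langle g_1,g_2\rangle
\]
of it, such that $\Lambda_0$ has critical exponent greater than $1/2$. Fix also a free basis of $\Lambda_0$.

Reduced words of $\Lambda$ give uniform quasi-geodesics in the hyperbolic plane. Hence $|\gamma|=O(1+\log\|\gamma\|)$, and $\|\gamma'\|=O(\|\gamma\|)$ for all subwords $\gamma'$ of $\gamma$. Moreover, there is $c_0>0$ such that
\begin{equation}\label{vee}
\max\big(|\gamma''\xi|,\,|\gamma'^{-1}\xi|\big)\ge c_0e^{c_0n}|\xi|,\qquad \xi\in\R^2,
\end{equation}
whenever $\gamma''\gamma'$ is reduced and $|\gamma'|,|\gamma''|\ge n$. Indeed, along any geodesic the function $g^{-1}i\mapsto|g\xi|^2$ has the form $ae^s+be^{-s}$ with $a,b\ge0$, and the geodesic from $\gamma''^{-1}i$ to $\gamma'i$ passes within bounded distance of $i$.

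Identify the torus $\R^2/\Z^2$ with $Q=[0,1)^2$. A letter $g$ takes $y\in Q$ to $gy-z\in Q$, and we call $z\in\Z^2$ the {\it carry}. The {\it itinerary} of $y$ along a reduced word $\gamma$ is its sequence of carries.

{\it There are $O(|\gamma|^2\|\gamma\|)$ itineraries along $\gamma$.} To see this, let $\gamma_0=1,\gamma_1,\dots$ be the successive partial products of $\gamma$. Draw on the torus the closed geodesics on which a coordinate of some $\gamma_iy$ is an integer. The itinerary is constant on each cell of this arrangement. Two distinct curves meet in $O(\|\gamma\|)$ points, since their intersection number is, up to sign, an entry of some $\gamma_i\gamma_j^{-1}$. Euler's formula now gives the bound.

For some $\delta>0$ and arbitrarily large $T$, the group $\Lambda_0$ has more than $T^{1+2\delta}$ elements of norm at most $T$. Sort them by length and by first and last letters, and append a letter if necessary. We obtain a set $S\subset\Lambda_0$ of at least $T^{1+\delta}$ words of a common length $L$ and of norm $O(T)$, all of whose products are reduced. We fix $T$ so large that
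\begin{equation}\label{kappa}
\kappa^2:=|S|^{-2}\sum_{\gamma\in S}\#\{\text{itineraries along }\gamma\}<1.
\end{equation}
For large $T$ the set $S$ is too big to lie in a coset of a cyclic group, so $S^{-1}S$ generates a Zariski dense subgroup.

By strong approximation and the theorem of Bourgain and Gamburd \cite{BG}, we may fix a prime $p$ such that the Cayley graphs of the groups $SL_2(\Z/p^k)$ with respect to $S^{-1}S$ form an expander family. Let $Y_k\subset Q$ be the set of points of order exactly $p^k$; the group $SL_2(\Z/p^k)$ acts on it transitively. Thus on the functions of mean zero on $Y_k$ we have
\begin{equation}\label{gap}
\Big\||S|^{-1}\sum_{\gamma\in S}\gamma\Big\|\le\rho<1,
\end{equation}
with $\rho$ independent of $k$.

\medskip
{\bf C. The labelled graph.} The graph depends on a large integer $D$, on numbers $\sigma_1,\dots,\sigma_m\in\{-1,0,1\}$, and on an integer $k_0$, which is always taken large in terms of all the other data. The constants $C_1,c_2,C_3,C_4$ below depend only on $\Lambda$, $S$ and $p$. It is essential that they do not depend on $m$.

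Start with a vertex $\ast$ carrying one loop for each basis element of $\Lambda_0$ and a path spelling $g_1^m$. At the $j$-th vertex of this path attach a circle spelling $g_2^{2D}$, and insert an additional {\it marked} edge in the middle of this circle. Call the resulting graph $\CC$. Let $\zeta_j$ be the reduced loop at $\ast$ which goes once round the $j$-th circle. If marked edges are ignored, a reduced path in $\CC$ spells a reduced word of $\Lambda$. The marked edges on such a path are at least $2D$ apart.

The vertices of $\Theta$ of {\it level} $k\ge k_0$ are the pairs $(v,y)$, where $v$ is a vertex of $\CC$ and $y\in Y_k$. Over an edge $e:v\to v'$ of $\CC$ we put the following edges.
\begin{itemize}
\item If $e$ carries a letter $g$, we put the edges $(v,y)\to(v',gy-z)$, labelled by $(e,z)$, where $z$ is the carry.
\item If $e$ is the marked edge of the $j$-th circle, we put an edge $(v,y)\to(v',p^{-\sigma_j}y)$, labelled by $e$, whenever both ends are vertices. These edges change the level by $\sigma_j$. We call them marked too, and we allow any set of them to be omitted.
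\end{itemize}
Call $y'\in Y_{k'}$ {\it bad} if its distance to $Y_k$ is less than $p^{-2k}$ for some $k$ with $k_0\le k<k'$. The proportion of bad points in $Y_{k'}$ is $O(\sum_{k\ge k_0}p^{2k}p^{-4k})=O(p^{-2k_0})$. We delete all edges at the vertices $(v,y')$ with $y'$ bad.

Finally, put $n_0=|Y_{k_0}|$ and add a vertex $o$. For each $y\in Y_{k_0}$ add an arc $t_y$ from $o$ to $(\ast,y)$, and for each $j\le m$ add a family of $n_0$ loops at $o$. These arcs and loops have length $k_0$, and each of their edges gets a letter of its own. The new vertices have level $k_0$. This completes the labelled graph $\Theta$.

\smallskip
(C1) {\it A reduced path which extends $C_1k$ edges to both sides of a vertex of level $k$ is the only path with its label.}

Suppose that two different paths have the same label and extend $n$ edges to both sides of vertices $(v,y)$ and $(v,y')$, where $y\in Y_k$. They contain no new edges, and so they cover the same reduced path in $\CC$. Since $y'$ is not bad, $\xi=y-y'$ has length at least $p^{-2k}$. The carries agree, so the difference of corresponding points evolves linearly. Its length never exceeds $\sqrt2$. Hence (\ref{vee}) gives
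\[
\sqrt2\ge c_0e^{c_0n/2}\,p^{-1-n/(2D)}\,p^{-2k}.
\]
For $D\ge 2c_0^{-1}\log p$ this implies $n<C_1k$. We take $C_1\ge2$.

\smallskip
(C2) {\it A cyclically reduced closed path through a vertex of level $k$ has length at least $c_2k$.}

If the path contains a new edge, its length is at least $\max(k_0,k-k_0)$. Otherwise let it have length $n$, start at $(v,y)$ with $y\in Y_k$, spell $\gamma\ne1$ and contain $j\le n/2$ marked edges. The powers of $p$ cancel, since the path returns to its level. Therefore $(\gamma-1)y\in p^{-j}\Z^2$. So either $j\ge k$, or $p^{k-j}$ divides the nonzero integer $\det(\gamma-1)=2-\tr\gamma$, which has size $e^{O(n)}$. This proves (C2).

\smallskip
Put $\beta=60C_1$ and fix $D\ge\max(2\beta,\,2c_0^{-1}\log p)$. Call a cyclically reduced closed path {\it $k$-short} if it meets level $k$ and has length at most $\beta k$. Such a path stays at levels between $k/2$ and $2k$.

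\smallskip
(C3) {\it There are at most $e^{C_3k}$ $k$-short paths. Each of them is a nontrivial word of length at most $C_3$ in the free basis determined by any spanning tree of its image.}

The vertices other than $o$ have degrees bounded independently of $m$, and $o$ has degree $(2m+1)n_0$. A $k$-short path visits $o$ at most $2\beta+1$ times. This gives the first statement for large $k_0$. For the second, cut the path into $s=O(\beta/c_2)$ segments of length less than $c_2k/4$. By (C2) they are embedded, and any two have connected or empty intersection. So the image has rank at most $s^2$, and each edge is traversed at most $s$ times.

From now on $d$ is any integer with $d>C_3$ and $d\equiv2\pmod 8$.

\medskip
{\bf D. An idempotent of rank one at each level.} Each itinerary along a word $\gamma\in S$ defines a word in $\FF$. Let $a\in\R[\FF]$ be the sum of all these words, divided by $|S|$. By (\ref{kappa}) we have $\|a^i\|_2=\kappa^i$. Haagerup's inequality \cite{H} gives $\|a^i\|\le(iL+1)\kappa^i$ in the regular representation of $\FF$.

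On $\ell^2(X)$ write $a=a_0+a_1$, where $a_0$ counts the paths contained in $\Theta$. Let $a^{(i)}$ be the part of $a^i$ which counts the paths having no edge in $\Theta$. Removing the edges of $\Theta$ from $X$ leaves a forest, so $\|a^{(i)}\|\le(iL+1)\kappa^i$.

A path counted by $a_1^j$ consists of $j$ blocks, none of which lies in $\Theta$. By (\ref{star}), its edges in $\Theta$ belong to two consecutive blocks. Hence for $j\ge2$ we have, entry by entry,
\[
a_1^j\le\sum_{i=0}^{j-2}a^{(i)}\,a^2\,a^{(j-2-i)}.
\]
Thus $\|a_1^j\|$ decays exponentially, with constants depending only on $S$. In particular $1+\sum_{j\ge0}\|a_1^j\|\le C_4$.

Let $v_k$ be the constant unit vector on $\{\ast\}\times Y_k$, and let $P=\sum_{k\ge k_0}v_kv_k^\ast$. We write $o(1)$ for a quantity which tends to zero as $k_0\to\infty$, uniformly in the level. The matrix $a_0^n$ is bounded, entry by entry, by the $n$-th power of the averaging operator in (\ref{gap}). The two matrices agree outside a proportion $o(1)$ of the columns at each level. On these columns the larger one has norm at most $\rho^n+o(1)$. Hence $\|a_0^n-P\|\le2\rho^n+o(1)$.

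By (\ref{star}) again,
\[
a^\ell=a_1^\ell+\sum_{i+j<\ell}a_1^i\,a_0^{\ell-i-j}\,a_1^j.
\]
Put $w_k=(1-a_1)^{-1}v_k$ and $w'_k=(1-a_1^\ast)^{-1}v_k$. We conclude that for any $\e>0$ there is $\ell$ such that, for all large $k_0$,
\begin{equation}\label{idem}
\|a^\ell-E\|\le\e,\qquad\text{where}\quad E=\sum_{k\ge k_0}w_k\,w_k'^{\,\ast}.
\end{equation}

We treat $o$ as one more level and put $w_{k_0-1}=w'_{k_0-1}=\delta_o$. Let $J,J':\ell^2\{k\ge k_0-1\}\to\ell^2(X)$ be the operators with columns $w_k$ and $w_k'$. For $n\ge1$ the operator $a_1^n$ has no entries between vertices of $\Theta$. Therefore
\begin{equation}\label{JJ}
J'^{\,\ast}J=1,\qquad \|J\|\le C_4,\qquad\|J'\|\le C_4.
\end{equation}

{\bf E. The swindle.} Fix an integer $R>16e^{2C_3}$. Let $\alpha$ be the automorphism of $C^\ast(U)$ induced by the dilation $x_{ij}\mapsto R^{2(j-i)}x_{ij}$. It is homotopic to the identity through dilations.

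Normalize the Haar measure so that a bounded fundamental domain $\Omega$ for $A$ has volume one. Left convolution on $L^2(U)=L^2(\Omega)\otimes\ell^2(A)$ gives a homomorphism $\iota:C^\ast(U)\to\mathcal K\otimes C^\ast_r(A)$. For $f\in C_c(U)$, let $f_{[k]}\in\C[A]$ be the restriction of $\alpha^kf$ to $A$. Let $e_0$ be the projection onto the constants in $L^2(\Omega)$. Uniform continuity of $f$ and Schur's test give
\begin{equation}\label{disc}
\|\iota(\alpha^kf)-e_0\otimes f_{[k]}\|\to0\qquad(k\to\infty).
\end{equation}

The dimension $h=d(d-1)/2$ of $U$ is congruent to $1$ modulo $4$. Let $u\in1+M_s(C^\ast(U))$ be the Cayley transform of a right invariant Dirac operator on $U$, and put $u_i=\alpha^iu$. The class of $\iota(u)$ in $K_1(C^\ast_r(A))$ is the index of the Dirac operator of $N$. The same is then true of every $\iota(u_i)$.

Consider the homotopies of infinite unitary matrices
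\begin{align*}
1&\sim\operatorname{diag}(u_0,u_0^{-1},u_2,u_2^{-1},u_4,\dots)\\
&\sim\operatorname{diag}(u_0,u_1^{-1},u_1,u_3^{-1},u_3,\dots)
\sim\operatorname{diag}(u_0,1,1,\dots).
\end{align*}
The first and the third are the usual rotations in $2\times2$ blocks, and the second is given by dilations. All three are continuous in norm. Every matrix which occurs has the form $1+(\alpha^if_{il})_{i,l\ge0}$, where $f_{il}=0$ for $|i-l|>1$ and $f_{i+2,l+2}=f_{il}$ for $i,l\ge1$.

Subdivide the homotopy and approximate the entries of the $f_{il}$ by compactly supported piecewise linear functions with rational data. We obtain matrices $b_0,\dots,b_t=1$ and $b'_0,\dots,b'_{t-1}$ of the same form, such that $b_0=\operatorname{diag}(1+f,1,1,\dots)$ with $\|1+f-u\|<1/4$, and
\begin{equation}\label{chain}
\|b'_ib_i-1\|<\frac1{4C_4^2},\qquad\|b'_ib_{i+1}-1\|<\frac1{4C_4^2}.
\end{equation}
Now replace the index $i$ by the level $k=k_0-1+i$, and the entry $\alpha^if_{il}$ by $(f_{il})_{[k]}$. This gives matrices over $\C[A]$. By (\ref{disc}) they still satisfy (\ref{chain}) for large $k_0$.

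Split each function into the positive and negative parts of its real and imaginary parts. Up to an error $o(1)$, each of our matrices is then $1$ plus a combination, with scalar $s\times s$ coefficients independent of $k_0$, of matrices
\[
T_j=\sum_{k\in P_j}e_{k+\sigma_j,\,k}\otimes\nu_{j,k},\qquad j=1,\dots,m.
\]
Here the $e_{k',k}$ are matrix units and $\sigma_j\in\{-1,0,1\}$. The probability measure $\nu_{j,k}$ is proportional to $(\varphi_j)_{[k]}$ for a fixed function $\varphi_j\ge0$. Each $T_j$ is of one of two kinds. In the {\it first kind}, $P_j$ is an infinite progression with difference $2$, and the level $k_0-1$ does not occur. In the {\it second kind}, $T_j$ has a single entry, which lies in the row or the column $k_0-1$.

This fixes $m$ and the $\sigma_j$ in {\bf C}. Over the $j$-th circle we keep only the marked edges which start at levels $k\in P_j$. It remains to choose $\e$, then $\ell$ as in (\ref{idem}), and then $k_0$. From now on $C$ denotes constants which do not depend on these three parameters.

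\medskip
{\bf F. Random voltages.} We choose the voltages independently, as follows.
\begin{itemize}
\item A marked edge over the $j$-th circle, starting at level $k$, has law $\nu_{j,k}$. One edge of each loop of the $j$-th family has law $\nu_{j,\min P_j}$.
\item An unmarked edge over $\CC$ at level $k$ is {\it small}: its voltage is uniform among the matrices with entries in $[0,R^k]$. One edge of each arc $t_y$ is small, with $k=k_0$.
\item The other new edges have trivial voltage.
\end{itemize}
Small voltages are negligible at the scale $R^{2k}$ of $\nu_{j,k}$. So if $g,g'$ are products of boundedly many small voltages of levels within $2$ of $k$, and of their inverses, then
\begin{equation}\label{small}
\|g\,\nu_{j,k}\,g'-\nu_{j,k}\|_{\ell^1}=o(1).
\end{equation}

A nontrivial word of length less than $d$ is not a law in $A$. Indeed, write it as $x_{i_1}^{n_1}\cdots x_{i_l}^{n_l}$ with distinct adjacent indices, and substitute $x_i=1+\sum_{j:\,i_j=i}e_{j,j+1}$. The entry in position $(1,l+1)$ is then $n_1\cdots n_l\ne0$.

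Take a $k$-short path, and a spanning tree of its image containing the edges with prescribed trivial voltage. Fix the voltages on the tree. By (C3), triviality of the voltage of the path is a nontrivial polynomial condition, of degree less than $d$, on at most $C_3$ random elements. The law of each of them is at most $C$ times the uniform measure on a box with sides at least $R^{k/2}$. By the Schwartz--Zippel bound, the condition holds with probability at most $CR^{-k/2}$.

Hence {\it the probability that some $k$-short path has trivial voltage is at most $C4^{-k}$}. Suppose that this happens for no $k$. Then a simple closed path in $\tilde\Theta$ which meets level $k$ has length greater than $60C_1k$. By (C1), Proposition \ref{sc} applies to the component of $o$, with $r=5k_0$.

\medskip
{\bf G. Lifting the matrices $T_j$.} We show that {\it with high probability there are $y_j\in\C[\FF]$, supported on words of length at most $5k_0/2$, such that}
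\begin{equation}\label{lift}
\|y_j-JT_jJ'^{\,\ast}\|_{\ell^2(\tilde X)}\le C\e.
\end{equation}
We will use {\it domination}: if the blocks of an operator on $\ell^2(X)\otimes\ell^2(A)$ are bounded in norm by the entries of a nonnegative matrix, then the operator is bounded by the norm of that matrix.

Let $T_j$ be of the first kind, and put $\sigma=\sigma_j$. Let $Z$ be the sum of all words of $\FF$ lying over the loop $\zeta_j$; their number is at most $C$. We set
\[
y_j=p^{|\sigma|}\,a^\ell Za^\ell.
\]
On $\ell^2(X)$ write $Z=Z'+\sum_ez_e$. Here the matrix units $z_e$ correspond to the paths in $\Theta$ over $\zeta_j$, each indexed by its marked edge $e$, and $Z'$ counts the remaining paths. For $k\in P_j$, the number of such paths starting at level $k$ is
\[
n_k=(1-o(1))\,p^{-|\sigma|}\,(|Y_k|\,|Y_{k+\sigma}|)^{1/2}.
\]
By (\ref{star}),
\begin{equation}\label{EZE}
EZ'E=0,\qquad Ez_eE=(|Y_k|\,|Y_{k+\sigma}|)^{-1/2}\,w_{k+\sigma}w_k'^{\,\ast}.
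\end{equation}
So by (\ref{idem}) and domination, $Z'$ contributes at most $C\e$ to $y_j$.

Put $K_e=a^\ell z_ea^\ell$, and let $x_e$ be the operator on $\ell^2(\tilde X)$ given by the lifts of the same paths. It depends on $\omega_e$ and on small voltages only. Let $\bar x_e$ be its average over $\omega_e$. By (\ref{small}) and domination, $\sum_e\bar x_e$ is within $o(1)$ of $\sum_eK_e\otimes\nu_{j,k(e)}$, where $k(e)$ is the initial level of $e$. By (\ref{idem}) and (\ref{EZE}), the latter sum is within $C\e$ of $p^{-|\sigma|}JT_jJ'^{\,\ast}$.

It remains to estimate the operators
\[
\Delta_k=\sum_{k(e)=k}(x_e-\bar x_e).
\]
By (\ref{star}), for different $k$ they occupy disjoint sets of rows and disjoint sets of columns. So it is enough to estimate each of them. Let $n=4k^2$, and let $\|\cdot\|_n$ be the Schatten norm for the product of the usual trace and the canonical trace of $\C[A]$. For independent random signs $\theta_e$ we have
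\[
\mathbb E\|\Delta_k\|_n^n\le2^n\,\mathbb E\Big\|\sum\theta_ex_e\Big\|_n^n\le2^n\,\mathbb E\Big\|\sum\theta_eK_e\Big\|_n^n.
\]
The first inequality is symmetrization, with the small voltages fixed. For the second, expand the trace as a sum over closed paths. Each term is a nonnegative number times the trace of an element of $A$, and this trace is $0$ or $1$.

The operator $\sum\theta_eK_e$ has rank at most $n_k$. By (\ref{idem}) and (\ref{EZE}), its norm is at most $C\e+C|\sum\theta_e|/n_k$. Since $n/n_k=o(1)$, Khintchine's inequality gives
\[
\mathbb E\|\Delta_k\|_n^n\le n_k(C\e)^n.
\]
Outside an event of probability $2^{-k}$, the quantity $\|\Delta_k\|_n^n$ is at most $2^k$ times its mean. The finite matrix $(\Delta_k^\ast\Delta_k)^{n/4}$ involves only $e^{O(k)}$ elements of $A$, because $A$ has polynomial growth. By the Cauchy--Schwarz inequality, $\|\Delta_k\|^n\le e^{O(k)}\|\Delta_k\|_n^n$. Taking $n$-th roots, we get $\|\Delta_k\|\le C\e$ for large $k_0$. This proves (\ref{lift}) for the first kind.

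Let $T_j$ be of the second kind, with the single entry $\nu$. Let $x\in\C[\FF]$ be the average of the labels of the $j$-th family of loops. These labels freely generate a group which fixes $o$ and acts freely on the other vertices of $X$. By Haagerup's inequality, $x$ is within $2n_0^{-1/2}$ of $\delta_o\delta_o^\ast\otimes\hat\nu$, where $\hat\nu\in\C[A]$ is the average of the voltages of the loops. The moment argument above, with scalars $K_e=1/n_0$, gives $\|\hat\nu-\nu\|\le\e$ outside an event of probability $2^{-k_0}$.

Put $V=n_0^{-1/2}\sum_yt_y$. On $\ell^2(X)$ we have $V\delta_o=v_{k_0}$. All other paths counted by $V$ avoid the edges of $\Theta$, so $\|V\|\le3$. According as the entry of $T_j$ lies on, below or above the diagonal, we set
\[
y_j=x,\qquad y_j=a^\ell Vx,\qquad\text{or}\qquad y_j=xV^\ast a^\ell.
\]
Since $Ev_{k_0}=w_{k_0}$ and $E^\ast v_{k_0}=w'_{k_0}$, the estimate (\ref{lift}) follows from (\ref{idem}), (\ref{small}) and domination.

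\medskip
{\bf H. End of the proof of Theorem \ref{thm3}.} For large $k_0$, the probabilities of the exceptional events in {\bf F} and {\bf G} have sum less than $1$.

We can avoid all these events by a {\it computable} voltage. Each of them is a decidable condition on finitely many voltages. The laws are rational, finitely supported and computable, and the probabilities have a computable geometric bound. So the conditional expectation of the number of exceptional events, given finitely many voltages, is a computable real number. Choose the voltages one at a time, searching for a value which keeps this expectation less than $1$. Such a value always exists, and in the end no exceptional event occurs.

Let $K$ be the aspherical complex given by Proposition \ref{sc} for the component of $o$. In the expressions for $b_i$ and $b_i'$, replace each $T_j$ by $y_j$. This gives $s\times s$ matrices $\tilde b_i$, $\tilde b_i'$ over $\C[\FF]$, with $\tilde b_t=1$. By (\ref{JJ}), (\ref{chain}) and (\ref{lift}), the matrices
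\[
\tilde b_i'\tilde b_i-1\qquad\text{and}\qquad\tilde b_i'\tilde b_{i+1}-1
\]
have norm at most $1/4+C\e$ on $\ell^2(\tilde X)$. We choose $\e$ so that this is less than $1/2$. By Proposition \ref{sc}, they then have norm less than $1$ over $C^\ast_r(\pi_1K)$.

Thus the polygonal path through $\tilde b_0,\dots,\tilde b_t=1$ consists of left invertible matrices. Invertible elements form an open and closed subset of the left invertible ones. Hence $\tilde b_0$ is invertible and represents zero in $K_1(C^\ast_r(\pi_1K))$.

On the other hand, $\tilde b_0$ involves only the loops at $o$, and in $\pi_1K$ these are equal to their voltages. So $\tilde b_0$ is a matrix over $\C[A]$ within $C\e$ of $1+f_{[k_0-1]}$. For small $\e$ it represents the index of the Dirac operator of $N$, by (\ref{disc}). This index therefore vanishes in $K_1(C^\ast_r(\pi_1K))$.

A breadth-first spanning tree of the component of $o$ shows that $K$ is homotopy equivalent to the wedge of $N$ and the bouquet, with a computable sequence of $2$-cells attached. The group $\pi_1K$ is torsion-free, so the letters and the standard generators of $A$ have infinite order in it. Theorem \ref{thm5} of the Appendix now gives the finite complex $Y$. The inclusion $\pi_1K\subset\pi_1Y$ induces a homomorphism of reduced $C^\ast$-algebras, and Theorem \ref{thm3} follows. \qed

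\medskip
{\bf I. Surgery.} Call a finite complex {\it invisible} if its chain complex with coefficients in the reduced $C^\ast$-algebra of its fundamental group is contractible. The extended $L^2$-homology of an invisible closed manifold vanishes, so it satisfies (i) of Theorem \ref{thm1}, cf. \cite{FW}, \S 1.

We construct {\it an invisible closed manifold of dimension $q=2h+1$ which becomes aspherical after attaching finitely many cells of dimensions between $h+1$ and $q$}.

Let $F$ be the free group on two generators, and put
\[
\Pi=\pi_1Y\times F^{h+1}.
\]
The $q$-dimensional complex $B\Pi=Y\times(S^1\vee S^1)^{h+1}$ contains the parallelizable manifold $M_0=N\times T^{h+1}$. Let $\A$ be the real reduced $C^\ast$-algebra of $\Pi$. Since $F$ is not amenable, its chain complex over its reduced $C^\ast$-algebra is equivalent to a projective module in degree one. Hence $H_i(\Pi;\A)=0$ for $i\le h$.

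We claim that the symmetric signature of $M_0$ vanishes in the free $L$-group $L_q(\A)$. Over the complex $C^\ast$-algebra, the symmetric signature of $N$ is the index of the signature operator \cite{HR}. Since $N$ is parallelizable, this is a multiple of the Dirac index, so it vanishes over $C^\ast_r(\pi_1Y)$. For a real $C^\ast$-algebra $\mathcal B$, the projective group $L_1(\mathcal B)$ is naturally isomorphic to $K_1(\mathcal B)/\eta K_0(\mathcal B)$, cf. \cite{LNS}. By the Wood exact sequence, it embeds in $L_1(\mathcal B\otimes\C)=K_1(\mathcal B\otimes\C)$. As $h\equiv1\pmod4$, the real projective signature of $N$ vanishes too. The product with a circle maps projective $L$-groups to free ones, and the claim follows.

By framed surgery, replace $M_0$ by a manifold $M_1$ with an $h$-connected map to $B\Pi$. Then $H_i(M_1;\A)=0$ for $i<h$. By the Hopf exact sequence, $H_h(M_1;\A)$ is generated by finitely many spheres. Represent them by $r$ disjoint embeddings of $S^h\times D^{h+1}$. Let $H$ be the $h$-th homology of their exterior with coefficients in $\A$, and let $\mathsf m,\mathsf l:\A^r\to H$ be given by the meridians and the longitudes.

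We use the standard description of odd-dimensional surgery (\cite{W1}, \S 6; \cite{CS}, \S 2; \cite{R1}):
\begin{enumerate}
\item[(a)] The map $(\mathsf m,\mathsf l):\A^{2r}\to H$ is onto, and its kernel is a Lagrangian of the skew-hermitian hyperbolic form. This Lagrangian and the span of the meridians make a formation which represents the symmetric signature.
\item[(b)] For any matrix $B_0$ over $\Z[\Pi]$, a regular homotopy of the embeddings replaces $\mathsf l$ by $\mathsf l+\mathsf m(B_0+B_0^\ast)$.
\item[(c)] If $\mathsf l$ is an isomorphism, then surgery on the embeddings gives an $\A$-acyclic manifold.
\end{enumerate}
A formation represents zero exactly when, after stabilization, its two Lagrangians have a common Lagrangian complement (\cite{R2}, \S 9). Stabilization is realized by adding trivial embeddings. A Lagrangian complement to the meridians is the graph of a self-adjoint matrix. So we may assume that $\mathsf l+\mathsf mB$ is an isomorphism for some $B=B^\ast\in M_r(\A)$.

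This is an open condition on $B$. We may therefore take $B=(B_0+B_0^\ast)/t^2$, where $t$ is an integer and $B_0$ has entries in $\Z[\Pi]$. Replace each sphere by the connected sum of $t$ parallel copies of it. Since $\Q\subset\A$, this does not change $H$, and it replaces $\mathsf m$, $\mathsf l$ by $\mathsf m/t$, $t\mathsf l$. After the regular homotopy in (b), the longitudes become $t(\mathsf l+\mathsf mB)$. By (c), surgery now gives an invisible manifold $M$.

The map $M\to B\Pi$ is $h$-connected, and it takes $[M]$ to the class of the subcomplex $M_0$. Every $q$-cochain on $B\Pi$ is a cocycle. Evaluating on $M_0$ the cochains supported on one of its top cells, we see that $H^q(B\Pi;V)\to H^q(M;V)=V_\Pi$ is onto for every module $V$. So $H^i(B\Pi,M;V)=0$ for $i>q$. By \cite{W2}, up to homotopy $B\Pi$ is obtained from $M$ by attaching finitely many cells of dimensions between $h+1$ and $q$.

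\medskip
{\bf J. Reflection.} We recall the reflection trick (\cite{D}, \S 11.1). Let $Z$ be a finite connected complex with a subcomplex $Z_0$, triangulated as a flag complex. Gluing finitely many copies of $Z$ along the dual cones of $Z_0$, one obtains a connected complex $\mathcal D(Z,Z_0)$ which retracts onto each copy. It is aspherical if $Z$ is. Suppose that $Z$ is a compact orientable smooth manifold and $Z_0$ is a smoothly triangulated union of boundary components. Then $\mathcal D(Z,Z_0)$ is an orientable smooth manifold, bounded by the copies of $\partial Z-Z_0$.

To prove Theorem \ref{thm2}, let $Z$ be a smooth regular neighborhood of $Y$ in a Euclidean space, and take $\mathcal D(Z,\partial Z)$. The Dirac class of $N$ has infinite order in $K_1(Y)$, since $[N]\ne0$ in $H_h(Y;\Q)$. Because of the retraction, it has infinite order in $K_1(\mathcal D(Z,\partial Z))$. Its image under $\mu$ is zero, since $\pi_1Y$ is a subgroup of the fundamental group. \qed

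\medskip
{\bf K. Raising the codimension.} Let $M$ be an invisible closed orientable $q$-manifold. Suppose that an aspherical complex $\hat M$ is obtained from it by attaching finitely many cells of dimensions between $c$ and $q-j$, where $c\ge3$ and $j\ge0$. We construct a manifold $M'$ with the same properties, and with $(q,j)$ replaced by $(2q+1,j+1)$.

Put
\[
W=\mathcal D(M\times[0,1],\,M\times1),\qquad M'=\partial(W\times W).
\]
Let $\hat W$ be obtained from $W$ by enlarging each boundary component $M$ to $\hat M$. It is the result of the reflection trick applied to $\hat M\cup(M\times[0,1])$. Hence it is aspherical and retracts onto each copy of $\hat M$.

The manifold $M'$ is a graph of spaces, with vertex spaces $M\times W$ and $W\times M$ and with edge spaces $M\times M$. Let $\hat M'$ be the same graph of spaces formed with $\hat M$ and $\hat W$. Its vertex and edge spaces are aspherical, and the inclusions are injective on fundamental groups. So $\hat M'$ is aspherical.

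The complex $\hat M'$ is obtained from $M'$ by attaching pieces $e\times W$, $W\times e$ and $e\times e'$, where $e,e'$ are cells of $\hat M-M$. Since $W$ has nonempty boundary, it is homotopy equivalent to a $q$-dimensional complex. So up to homotopy we attach finitely many cells of dimensions between $c$ and
\[
2q-j=(2q+1)-(j+1).
\]

All vertex and edge spaces of $M'$ are invisible, since they have the factor $M$. Their fundamental groups are subgroups of $\pi_1M'$, so their chain complexes remain contractible over $C^\ast_r(\pi_1M')$. By the Mayer--Vietoris sequence, $M'$ is invisible.

To prove Theorem \ref{thm1}, choose $d$ with $h\ge c$ and start with the manifold of {\bf I}, for which $j=0$. Applying the above construction $c$ times, we obtain (i) and (ii) in some dimension $n$. The product with a circle preserves both properties, and this gives all larger dimensions. \qed

\section*{\bf Appendix: A relative aspherical embedding theorem}

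When $K_0$ is a bouquet of circles, the following statement is essentially the theorem of Sapir \cite{S}. We need the relative form, in which $K_0$ remains a subcomplex.

\begin{theorem}\label{thm5}
Let $K_0$ be a finite connected complex. Let an aspherical complex $K$ be obtained from $K_0$ by attaching $2$-cells along a computable sequence of words $r_0,r_1,\dots$ in finitely many loops, each of infinite order in $\pi_1K$. Then one can attach finitely many $1$-cells and $2$-cells to $K_0$ so that the resulting complex $Y$ is aspherical and $\pi_1K_0\to\pi_1Y$ factors through an embedding $\pi_1K\to\pi_1Y$.
\end{theorem}

The proof occupies the next three paragraphs.

\subsection*{1. A graph of configurations} Take a deterministic counter machine with the following behaviour. Started in the state $q_0$ with counters $(i,0,\dots,0)$, it prints $r_i$ and halts in the state $q_1$ with the same counters. We may assume that each step changes the state.

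We may also assume that the machine has no periodic configuration. For this, add a counter which is increased after each step of the main program and is emptied only in a final phase, during which counters only decrease.

Encode the counters as the exponents of the primes $3,5,\dots$ in an odd integer $n$. We obtain a graph $\G$ with vertices $(q,n)$, where $q$ is a state and $n\in\Z$ is odd. Its edges form finitely many families
\begin{equation}\label{rule}
(q,\lambda n)\to(q',\lambda'n),\qquad n\in I.
\end{equation}
Here $q\ne q'$, the numbers $\lambda,\lambda'$ are odd, and $I$ is a two-sided arithmetic progression of odd integers. Each family has a label $s$, which is the printed letter or is empty. We add one more family of the form (\ref{rule}), with empty label:
\[
(q_1,n)\to(q_0,n),\qquad n\in I=\{1,3,9,\dots\}.
\]

At most one edge leaves each vertex of $\G$, and every cycle uses the last family. So each component of $\G$ has at most one cycle, and the cycles spell the words $r_i$, once each.

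\subsection*{2. A new presentation} Wedge $K_0$ with circles $u_{q,n}$, $v_{q,n}$ and $e_{\rho,n}$, for all states $q$, all families $\rho$ and all odd $n$. For each family (\ref{rule}) and each $n\in I$, attach two $2$-cells according to the relations
\begin{equation}\label{cells}
e_{\rho,n}=u_{q,\lambda n}^{-1}\,s\,u_{q',\lambda'n},\qquad e_{\rho,n}=v_{q,\lambda n}^{-1}\,v_{q',\lambda'n}.
\end{equation}
Call the result $K_1$. Eliminate the $e_{\rho,n}$ with $n\in I$, and put $g_x=u_xv_x^{-1}$ for each vertex $x$ of $\G$. The relations become $g_x=sg_{x'}$, one for each edge $x\to x'$. Elimination along a spanning forest of $\G$ shows that $K_1$ is homotopy equivalent, relative to $K_0$, to a wedge of $K$ and circles. These circles can be chosen to include all $e_{\rho,n}$ with $n\notin I$, together with either all the $u_x$ or all the $v_x$.

Fix $\rho$ and consider the first kind of cells in (\ref{cells}); the second kind is treated in the same way. Let $B\subset\pi_1K_1$ be generated by $s$ and by the three sequences $u_{q,n}$, $u_{q',n}$, $e_{\rho,n}$. It is a free group. It has a basis consisting of $s$ (if nonempty), all $u_{q,n}$, all $u_{q',n}$, and the $e_{\rho,n}$ with $n\notin I$. Replacing $u_{q',\lambda'n}$ by $e_{\rho,n}$ for $n\in I$ gives a second basis. In particular, each of the sequences freely generates a free group.

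For every sequence $x_n$ of generators of $K_1$, form the HNN extension with a stable letter $t_x$ and relations $t_xx_nt_x^{-1}=x_{n+2}$. We obtain an aspherical complex $K_2$ with $\pi_1K\subset\pi_1K_2$. After eliminating the $x_n$ with $n\ne1$, it consists of $K_0$, finitely many circles, and the cells (\ref{cells}).

\subsection*{3. Cancelling the cells} Let $B'$ be generated by $B$ and the stable letters of its three sequences. By Britton's lemma, $B'$ is the corresponding HNN extension of $B$. So it has an aspherical presentation complex $K_\rho\to K_2$ with finitely many generators, whose $2$-cells are the chosen cells $c_n$, $n\in I$.

Define an endomorphism $\phi$ of $B'$ fixing $s$. If $I$ is a progression with difference $\delta$, then $\phi$ fixes the stable letters and acts by
\[
u_{q,n}\mapsto u_{q,n+\lambda\delta},\qquad u_{q',n}\mapsto u_{q',n+\lambda'\delta},\qquad e_{\rho,n}\mapsto e_{\rho,n+\delta}.
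\]
This is an automorphism. If $I=\{1,3,9,\dots\}$, we put $\phi(x_n)=x_{3n}$ and $\phi(t_x)=t_x^3$ for each of the three sequences. In this case $\phi$ maps each of our two bases of $B$ injectively into itself. So $\phi$ is injective on $B$, and the subgroup generated by each sequence is its own preimage in $B$. By Britton's lemma, $\phi$ is injective on $B'$.

In both cases $\phi$ is realized by a self-map of $K_\rho$ which takes $c_n$ to $c_{n^+}$, where $n^+$ is the next element of $I$. Attach $K_\rho\times[0,1]$ to $K_2$, using the given map at one end and its composite with $\phi$ at the other. Do this for all $\rho$ and for both kinds of cells. The result is aspherical, and its fundamental group contains $\pi_1K_2$.

We have added finitely many cells of dimensions $1$ and $2$, and the $3$-cells $c_n\times[0,1]$. The boundary of such a $3$-cell passes once over $c_n$, once over $c_{n^+}$, and over no other cell of (\ref{cells}). Keep one cell $c_n$ in each family, and discard the others together with the $3$-cells. Call the remaining finite complex $Y$. The whole complex is recovered from $Y$ by successive elementary expansions, moving along each set $I$ away from the cell we kept. So the inclusion of $Y$ is a homotopy equivalence, and Theorem \ref{thm5} is proved. \qed

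\end{document}
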